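\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\OO}{\mathbb O}
\newcommand{\OF}{\mathcal O_F}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\uu}{\mathfrak u}
\newcommand{\vv}{\mathfrak v}
\newcommand{\He}{\mathcal H}
\newcommand{\e}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
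\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ch}{ch}
\newcommand{\std}{\mathrm{std}}

\begin{document}

\title[Degenerate Whittaker periods and nilpotent covers]{Degenerate Whittaker periods and covers of dual nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct local relative characters for the degenerate Whittaker period of every nilpotent orbit, over every local field of characteristic $0$. This answers a question of Mao, Wan and Zhang. For split groups and large residual characteristic, we evaluate these characters on all unramified representations. The value is given by a graded trace on the ring of functions on a cover of the Barbasch--Vogan dual orbit. We deduce the local $L$-factor of the period for every unramified Arthur parameter. Its denominator is the one conjectured by Mao, Wan and Zhang. Its numerator consists of central $L$-factors determined by Lusztig's special pieces, and differs in general from the conjectured one.
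\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Degenerate Whittaker periods}

Let $G$ be a split reductive group over a number field, with dual group $\hat G$. The conjecture of Lapid and Mao \cite{LM15} expresses the squared Whittaker coefficient of a generic cusp form as an Euler product. The local factors are regularized integrals of matrix coefficients. By the Casselman--Shalika formula, almost all of them are equal to $\Delta_G/L(1,\pi_v,\Ad)$, where $\Delta_G$ is a product of local zeta values. In the relative Langlands program \cite{SV17,BZSV24}, the Whittaker period is the one with which the other periods are compared.

Many periods, however, detect nontempered representations. Let $\hat\iota:\mathrm{SL}_2(\C)\to\hat G$ be the Arthur $\mathrm{SL}_2$ of such a representation, $\hat\OO\subset\hg$ its nilpotent orbit and $\hat H$ its centralizer. As a representation of $\hat H\times\mathrm{SL}_2$, we have
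\begin{equation}\label{eq:rhok}
\hg=\bigoplus_{k\ge0}\hat\rho_k\otimes\Sym^k .
\end{equation}
A rational element $f$ of the Barbasch--Vogan dual orbit $\OO=\hat\OO^\vee\subset\g$ determines a unipotent subgroup $U$ and a character $\psi_f$. The substitute for the Whittaker coefficient is the degenerate Whittaker period
$$
\mathcal P_f(\phi)=\int_{[U]}\phi(u)\psi_f(u)^{-1}\,du .
$$
For a discrete automorphic representation lifted from a tempered packet $\Pi$ with dual group $\hat H^\circ$, Mao, Wan and Zhang \cite{MWZ26} conjectured that
\begin{equation}\label{eq:MWZ}
\frac{|\mathcal P_f(\phi)|^2}{\langle\phi,\phi\rangle}\ \text{``$=$''}\ \frac{L(\frac12,\Pi,\hat\rho_{\hat\iota})}{\prod_kL(\frac k2+1,\Pi,\hat\rho_k)} .
\end{equation}
Here $\hat\rho_{\hat\iota}$ is the sum of the irreducible symplectic representations which occur an odd number of times in $\bigoplus_{k\text{ odd}}\hat\rho_k$. (We quote the formula from the arXiv version.) This conjecture is one of the two inputs in their approach to the numerical conjecture of \cite{BZSV24}, the other being a comparison of relative trace formulas.

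To give \eqref{eq:MWZ} a precise meaning, one has to solve two local problems:
\begin{enumerate}
\item to define the local relative characters of $\mathcal P_f$ at all places;
\item to compute them at the unramified places.
\end{enumerate}
The first is raised in the remark following the conjecture in \cite{MWZ26}. The difficulty is that the models are not unique, and the representations do not occur in the Plancherel formula. Le and Wang \cite[Section 7]{LW25} addressed both problems for the orbit attached to $\mathrm{Spin}_9\backslash F_4$, by means of the minimal representation of $E_7$. In this paper, we solve them for all split groups and all nilpotent orbits.

\subsection{Local relative characters}

Let $F$ be a local field of characteristic $0$. We show in Theorem \ref{thm:local} that the integral
$$
I_f(\phi)=\int_U\phi(u)\psi_f(u)^{-1}\,du
$$
has a canonical regularization for every smooth matrix coefficient $\phi$. No temperedness or uniqueness of models is needed. For unitary representations, the resulting Hermitian form is positive. If $F$ is nonarchimedean, it is an inner product on the whole twisted Jacquet module, and on the tempered spectrum it gives the Plancherel formula for $(U,\psi_f)\backslash G$ (Theorem \ref{thm:positive}).

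Now assume that all data are unramified and that the residual characteristic is large. Let $\omega_s$ be the zonal spherical function with Satake parameter $s$. To the orbit $\OO$ of $f$, the refined duality of \cite{LMM21,MMY23} attaches a finite cover of $\OO^\vee$. Let $\hat X$ be its affinization and $\Gamma$ its group of deck transformations. We attach to the rational form $f$ a conjugacy class $\gamma_f$ in $\Gamma$, and we prove in Theorem \ref{thm:density} that
\begin{equation}\label{eq:introdensity}
I_f(\omega_s)=\frac{\Delta_G}{L(1,s,\Ad)}\sum_{n\ge0}q^{-n/2}\tr\big((s,\gamma_f)\mid\C[\hat X]_n\big).
\end{equation}
For regular $f$, the variety $\hat X$ is a point and this is the formula of Lapid and Mao. In general, \eqref{eq:introdensity} has the form of the local numerical conjecture of \cite{BZSV24}, although the Whittaker space of $f$ is usually not hyperspherical.

\subsection{The local $L$-factor}

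Our main result is the value of $I_f(\omega_s)$ at Arthur parameters. Let $\OO=\hat\OO^\vee$ and
$$
s=t\cdot\hat\iota\big(\mathrm{diag}(q^{-1/2},q^{1/2})\big),
$$
where $t$ lies in a compact subgroup of $\hat H$. Let $Y$ be the finite fibre of $\hat X\to\hg$ over the nilpotent element defined by $\hat\iota$. For $y\in Y$, let $V_y$ be the normal space to the $\hat G$-orbit of $y$ in $\hat X$. It is symplectic, of dimension $\dim\OO^\vee-\dim\hat\OO$. Theorem \ref{thm:main} states that
\begin{equation}\label{eq:intromain}
I_f(\omega_s)=\Delta_G\cdot\frac{\sum_{y}L(\frac12,(t,\gamma_f),V_y)}{\prod_kL(\frac k2+1,t,\hat\rho_k)},
\end{equation}
where $y$ runs over the fixed points of $(t,\gamma_f)$ in $Y$.

Thus the denominator of \eqref{eq:MWZ} is confirmed in every case, while the numerator is governed by the failure of $\hat\OO$ to be special. For example, if $\hat\OO$ is the minimal orbit of $E_8$, then \eqref{eq:MWZ} contains a central value of degree $56$, and \eqref{eq:intromain} contains none. If $\hat\OO$ is the minimal orbit of $G_2$, then \eqref{eq:MWZ} contains the symmetric cube. We find instead the standard $L$-factor twisted by the two-dimensional Artin representation of the cubic algebra of $f$, as in Gross's conjecture (see \cite{BHLS25}).

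Our results are local, and we do not prove a global period identity. The class $\gamma_f$ is defined through a representation of a finite reductive group. We show that every class occurs, but we identify $\gamma_f$ with a Frobenius element only in the examples.

\subsection{Method and earlier work}

Regularized integrals of matrix coefficients were constructed for Whittaker periods in \cite{LM15,SV17}, and for Bessel periods in \cite{Liu16}. Our nonarchimedean argument uses compact open subgroups in the manner of M{\oe}glin and Waldspurger \cite{MW87}. In the unramified case, the integral stabilizes at depth zero. There it becomes a generalized Gelfand--Graev function of a finite group, of the kind used by Barbasch and Moy \cite{BM97} and by Ciubotaru, Mason-Brown and Okada \cite{CMO21} to study wavefront sets.

This reduces $I_f(\omega_s)$ to one element of the affine Hecke algebra. At $q=1$, that element turns out to be a character of the special unipotent representations of the \emph{complex} group $\hat G$, which were constructed by Barbasch and Vogan \cite{BV85} and related to $\hat X$ in \cite{LMM21}. We return from $q=1$ to general $q$ by positivity of the Kazhdan--Lusztig basis, together with Bezrukavnikov's description of that basis \cite{Be06,Be09}. The key point is that the Dynkin element of $f$ has minimal length in a suitable sense. This minimality goes back to \cite{BV85}, and Davis and Mason-Brown \cite{DM25} use it in a related way for Hodge filtrations. Dual Dynkin elements also appear in the work of Achar and Sommers \cite{AS02} on local systems.

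\subsection{Organization of this paper}

Section \ref{sec2} collects the results that we quote. The local relative characters are constructed in Section \ref{sec3}. In Section \ref{sec4}, we reduce the unramified integral to a finite reductive group, and in Section \ref{sec5} we prove \eqref{eq:introdensity}. The local $L$-factor is obtained in Section \ref{sec6}. Section \ref{sec7} contains examples.

\section{Preliminaries}\label{sec2}

\subsection{Degenerate Whittaker data}

Let $G$ be a connected reductive group over a local field $F$ of characteristic $0$. We use the same letter for a group or Lie algebra and its $F$-points. Fix a nontrivial unitary character $\psi$ of $F$ and a nondegenerate invariant symmetric form $\langle-,-\rangle$ on $\g$.

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\g$. We regard $h$ also as a cocharacter, with weight spaces $\g_i$. Choose a Lagrangian $\mathfrak l\subset\g_1$ for the form $\langle f,[X,Y]\rangle$, and a complement $\mathfrak l'$. We set
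$$
\uu=\mathfrak l\oplus\g_{\ge2},\qquad \vv=\g_{\le0}\oplus\mathfrak l',\qquad U=\exp\uu,\qquad \psi_f(\exp X)=\psi(\langle f,X\rangle).
$$
Then $\g=\vv\oplus\uu$, and $\psi_f$ is a character of $U$. When $\g_1\ne0$, the period in \cite{MWZ26} is defined using a theta series. Unfolding that series gives an integral of translates of $\mathcal P_f$ against a Schwartz function, so nothing is lost by working with $U$.

Since $\ad f$ is injective on $\g_{\ge1}$, the element $\Ad(u)^{-1}f-f$ is nonzero for $u\in U\setminus\{1\}$. It is orthogonal to $\uu$, while $f$ is orthogonal to $\vv$. Hence
\begin{equation}\label{eq:free}
\text{for each $u\in U\setminus\{1\}$, there is $X\in\vv$ with }\langle f,\Ad(u)X\rangle\ne0 .
\end{equation}

\subsection{Unramified data and measures}\label{sec:unr}

Let $F$ be nonarchimedean, with uniformizer $\varpi$ and residue field $\Fq$ of characteristic $p$. Let $G$ be split over $\OF$, with split maximal torus $T$, roots $\Phi$, Weyl group $W$ and $K=G(\OF)$. We say that $f$ is \emph{unramified} if the following hold:
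\begin{itemize}
\item $p$ exceeds a constant depending only on the root datum;
\item $\psi$ has conductor $\OF$, and $\langle-,-\rangle$ is perfect on $\g(\OF)$;
\item $h\in X_*(T)$, $f\in\g(\OF)$, and $(\ad f)^i:\g_i(\OF)\to\g_{-i}(\OF)$ is bijective for all $i\ge1$.
\end{itemize}
Data defined over a number field are unramified at almost all places. The bound on $p$ allows us to use exponentials on unipotent radicals, $\mathfrak{sl}_2$-theory modulo $p$, and the results of \cite{Lu92}. We take $\Vol(U\cap K)=1$.

For an operator $g$ on a space $V$, we write $L(z,g,V)=\det(1-q^{-z}g\mid V)^{-1}$. We set $\Delta_G=\prod_i\zeta_F(d_i)$, where the $d_i$ are the degrees of the basic invariants on $\hg$.

\subsection{The dual cover}

We denote Barbasch--Vogan duality, in either direction, by $\OO\mapsto\OO^\vee$. Its image consists of the special orbits. The codimension of an orbit is always taken in the nilpotent cone.

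For an orbit $\OO'\subset\hg$, let $A(\OO')$ be the component group of a centralizer in the adjoint group. Lusztig's $\ba$-invariant of a Springer representation attached to $\OO'$ is at most $\frac12\operatorname{codim}\OO'$ \cite[Section 10]{Lu92}. If $\OO'$ is special, we call an irreducible representation of $A(\OO')$ \emph{good} if it occurs in the Springer correspondence and equality holds. Lusztig's quotient $\bar A(\OO')$ is the quotient of $A(\OO')$ by the common kernel of the good representations \cite[13.1]{Lu84}. The corresponding Galois cover of $\OO'$ is the \emph{Lusztig cover}.

Let $\OO\subset\g$ be a geometric nilpotent orbit. Choose a Levi subgroup $L$ and a distinguished $L$-orbit $\OO_L\subset\OO$. Let $\tilde\OO_L$ be the Lusztig cover of $\OO_L^\vee$, and let $\hat P=\hat L\hat N$ be a parabolic subgroup of $\hat G$. The open orbit $\tilde\OO$ in $\hat G\times^{\hat P}(\tilde\OO_L\times\hat{\mathfrak n})$ is a finite cover of $\OO^\vee$, denoted $D(\OO,1)$ in \cite{MMY23}. We set
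$$
\hat X=\operatorname{Spec}\C[\tilde\OO],\qquad \Gamma=\operatorname{Aut}(\tilde\OO/\OO^\vee).
$$
The map $\kappa:\hat X\to\hg$ is finite. The action of $z\in\C^\times$ on $\hg$ by $z^2$ lifts to every equivariant cover of a nilpotent orbit. We use it to grade rings of functions, so that linear functions on $\hg$ have degree $2$.

\begin{thm}[{\cite[Chapters 6 and 9]{LMM21}, \cite{MMY23}}]\label{thm:LMM}
Assume that $\hat G$ is adjoint. Let $\mathfrak J$ be the maximal ideal of $\mathcal U=U(\hg)$ with infinitesimal character $h/2$. Its associated variety is the closure of $\OO^\vee$. There is a monoidal equivalence $\tau\mapsto X_\tau$ from representations of $\Gamma$ to $\hat G$-equivariant Harish-Chandra bimodules over $\mathcal U/\mathfrak J$, and $X_\tau\cong(\C[\hat X]\otimes\tau)^\Gamma$ as $\hat G$-modules.
\end{thm}

The \emph{special piece} of a special orbit is the union of the orbits having the same dual. Its transverse slices are quotients of vector spaces by finite groups \cite{KP89,FJLS23}. By \cite{JLSY26}, these groups embed into Lusztig's quotient through the fundamental group of the special orbit; see also \cite{Yu26}. We use this in the following form, and only for nonspecial Arthur orbits.

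\begin{thm}[\cite{KP89,FJLS23,JLSY26}]\label{thm:pieces}
The affinization of the Lusztig cover of a special orbit is smooth over the special piece.
\end{thm}

\begin{lem}\label{lem:Lusztigcover}
If $\OO$ is special, then $\tilde\OO$ is the Lusztig cover of $\OO^\vee$. In particular, $\Gamma\cong\bar A(\OO^\vee)$.
\end{lem}
\begin{proof}
We may assume that $\hat G$ is simple and adjoint. The cover factors as $\tilde\OO\to\OO_1\to\OO^\vee$, where $\OO_1$ is the open orbit in $\hat G\times^{\hat P}(\OO_L^\vee+\hat{\mathfrak n})$ and the first map is Galois with group $\bar A(\OO_L^\vee)$. A good representation $\sigma$ of $A(\OO_L^\vee)$ gives a local system on $\OO_1$. Its direct image $\mathcal V_\sigma$ on $\OO^\vee$ is, up to shift, the restriction of the parabolic induction of $IC(\OO^\vee_L,\sigma)$. Hence the Springer representation of each constituent of $\mathcal V_\sigma$ occurs in the induction of that of $\sigma$. Induction does not decrease $\ba$ and preserves the codimension of orbits, so these constituents are good. The good $\sigma$ include the trivial representation and are jointly faithful on $\bar A(\OO_L^\vee)$. It follows that $A(\OO^\vee)$ acts on the fibre of $\tilde\OO$ through $\bar A=\bar A(\OO^\vee)$.

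Thus $\tilde\OO$ corresponds to a subgroup $H\subset\bar A$, and $\Gamma=N_{\bar A}(H)/H$. For special $\OO$, the simple bimodules in Theorem \ref{thm:LMM} are in bijection with the irreducible representations of $\bar A(\OO)\cong\bar A$. This is \cite[Theorem III]{BV85}, extended to noneven orbits by Wong; see \cite[Section 1.1]{LMM21}. So $\Gamma$ and $\bar A$ have the same number of conjugacy classes. Now $\bar A$ is abelian or is one of $S_3,S_4,S_5$. In the last three cases, $N_{\bar A}(H)/H$ has at most $2,4,4$ classes if $H\ne1$, whereas $\bar A$ has $3,5,7$. In all cases we get $H=1$.
\end{proof}

\subsection{The affine Hecke algebra}\label{sec:Hecke}

In this subsection, $G$ is split and simply connected. The group $W_a=X_*(T)\rtimes W$ acts on the apartment $X_*(T)_{\mathbb R}$. It is a Coxeter group with respect to an alcove $C$ with vertex $0$.

\subsubsection{The canonical basis}
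Let $\He$ be the Hecke algebra of $W_a$, with $(T_r-v)(T_r+v^{-1})=0$ for simple reflections $r$. As coefficients, we allow rational functions of $v$ with no pole at $v>0$. At $v=q^{1/2}$, it is the Iwahori--Hecke algebra, and $T_w$ is $q^{-\ell(w)/2}$ times the characteristic function of a double coset. At $v=1$, it is $\C[W_a]$.

Let $c_w$ be the bar-invariant element with
$$
c_w\in(-1)^{\ell(w)}T_w+\sum_{y<w}v\Z[v]\,T_y .
$$
We have $c_xc_y=\sum_zh_{x,y,z}c_z$, where $h_{x,y,z}$ is a bar-invariant Laurent polynomial with nonnegative coefficients, of degree at most $\ba(z)$. We use freely the standard properties of cells, of $\ba$ and of the asymptotic ring \cite[Chapters 13--15 and 18]{Lu03}.

A finite standard parabolic subgroup $W_1$ has a bar-invariant idempotent $\e_1$, with $T_w\e_1=v^{\ell(w)}\e_1$ for $w\in W_1$. We have $c_w\e_1=0$ unless $w$ is minimal in $wW_1$. The elements $\e_1c_w\e_1$ with $w$ minimal in $W_1wW_1$ form a basis of $\e_1\He\e_1$. We write $\e$ for the idempotent of $W$.

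\subsubsection{The Satake transform}
For $b\in\He$, let $\Lambda(b)$ be the Satake transform of $\e b\e$. It is a function of $s\in\hat T/W$ and $v$, and $\Lambda$ takes the bar involution to $v\mapsto v^{-1}$ \cite{Lu83}. For dominant $\mu$, set
$$
A_\mu=\sum_{w\in W}w\left(\frac{e^\mu}{\prod_{\hat\alpha>0}(1-e^{-\hat\alpha})(1-v^{-2}e^{\hat\alpha})}\right)=\sum_\nu m_\nu^\mu(v^{-2})\,\chi_\nu ,
$$
where the $\chi_\nu$ are the irreducible characters of $\hat G$ and $m^\mu_\nu$ is Lusztig's $q$-analogue of weight multiplicity. Then $A_0$ is the graded character of the functions on the nilpotent cone, degree $n$ being weighted by $v^{-n}$. At $v=q^{1/2}$, we have $A_0(s)=L(1,s,\Ad)/\Delta_G$.

We put $\ch(b)=\Lambda(b)A_0$. Macdonald's formula reads
\begin{equation}\label{eq:Mac}
\omega_s(\mu(\varpi))A_0(s)=q^{-\langle\rho,\mu\rangle}A_\mu(s),\qquad \ch(T_w)=v^{\ell(w)-2\langle\rho,\mu\rangle}A_\mu .
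\end{equation}
In the second formula, $\mu$ is the dominant conjugate of $-w(0)$, so that $w$ is represented in $K\mu(\varpi)K$. We can specialize the coefficients of the $\chi_\nu$ at $v=1$. The multiplicity of $\chi_\nu$ in $\ch(w)$ is then the multiplicity of the weight $-w(0)$ in $\chi_\nu$. In particular, $\ch$ remains injective on $\e\C[W_a]\e$.

Let $\OO'\subset\hg$ be a nilpotent orbit of codimension $2a$. For an irreducible representation $\sigma$ of $A(\OO')$, let $R_\sigma(s,v)$ be the graded character of the space of sections of the corresponding vector bundle on $\OO'$. The grading is that of the functions on the universal equivariant cover.

\begin{thm}[Bezrukavnikov]\label{thm:Bez}
There are distinct elements $y_\sigma\in W_a$, minimal in their double cosets under $W$, such that $\ba(y_\sigma)=a$ and $\ch(c_{y_\sigma})=\pm v^aR_\sigma$.
\end{thm}
\begin{proof}
We explain how this follows from the literature. As conjectured by Ostrik \cite{Os00} and proved in \cite{Be06,Be09}, the nonzero $\ch(c_y)$ are, up to signs and powers of $v$, the graded Euler characteristics of the simple perverse coherent sheaves on the nilpotent cone. The support of the sheaf is the orbit closure attached to the two-sided cell of $y$ \cite[Theorem 4]{Be09}, whose codimension is $2\ba(y)$ \cite{Lu89}.

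The affinization of the universal equivariant cover of $\OO'$ is Gorenstein \cite{Br98}. Hence the sections of the bundle $\sigma$ form a Cohen--Macaulay module, which is the simple perverse coherent extension of that bundle, up to shift. This gives $\ch(c_{y_\sigma})=\pm v^kR_\sigma$ for some $k$.

The canonical module of the cover is generated by the top power of the symplectic form, in degree $\dim\OO'$. The same holds for the nilpotent cone. Moreover, $\sigma$ is self-dual, since $A(\OO')$ is a product of symmetric groups. By graded duality, the rational function $Q=R_\sigma/A_0$ satisfies $Q(s^{-1},v^{-1})=v^{2a}Q(s,v)$. Since $v^kQ$ is invariant under $v\mapsto v^{-1}$, we get $v^{2k}Q(s^{-1},v)=v^{2a}Q(s,v)$. Comparing degrees in $v$ gives $k=a$.
\end{proof}

\section{Local relative characters}\label{sec3}

In this section, $G$, $F$ and $f$ are arbitrary. If $F$ is nonarchimedean, we call a function $\phi$ on $G$ \emph{uniformly smooth} if it is bi-invariant under a compact open subgroup. If $F$ is archimedean, we require that $\phi$ be smooth and that all its left and right derivatives be $O(\|g\|^c)$, with $c$ independent of the derivative. Matrix coefficients of smooth vectors are uniformly smooth. In the archimedean case, this applies to unitary and to Casselman--Wallach representations.

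Put $z=\varpi^{-1}$ if $F$ is nonarchimedean, and $z=2$ otherwise. Let $\delta$ be conjugation by $h(z)$, which expands $U$. For $\beta\in C_c^\infty(U)$ and $j\ge0$, we set
$$
I^j(\phi,\beta)=\int_U\phi(u)\,\beta(\delta^{-j}u)\,\psi_f(u)^{-1}\,du .
$$
Recall that $u$ intertwines a character $\chi$ of a subgroup $J$ if $\chi(uku^{-1})=\chi(k)$ for all $k\in J\cap u^{-1}Ju$.

\begin{lem}\label{lem:average}
Let $F$ be nonarchimedean. Let $\theta$ be a character of $U$, and let $\chi$ be a character of a compact open subgroup $J\subset G$ which agrees with $\theta$ on $J\cap U$. Suppose that $J=B(J\cap U)$ for a closed subgroup $B\subset\ker\chi$ under which $\phi$ is bi-invariant. If $\beta\in C_c^\infty(U)$ is bi-invariant under $J\cap U$ and no element of its support intertwines $\chi$, then $\int_U\phi\beta\theta^{-1}=0$.
\end{lem}
\begin{proof}
The integral is unchanged if we replace $\phi$ by its average $\phi^\natural$ on both sides over $J\cap U$ against $\theta^{-1}$. By the assumption on $B$, this is also the average over $J$ against $\chi^{-1}$. So $\phi^\natural(k_1gk_2)=\chi(k_1k_2)\phi^\natural(g)$ for $k_1,k_2\in J$. Such a function vanishes at every element which does not intertwine $\chi$.
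\end{proof}

\begin{lem}\label{lem:shell}
Let $\phi$ be uniformly smooth and $\beta\in C_c^\infty(U\setminus\{1\})$.
\begin{enumerate}
\item If $F$ is nonarchimedean, then $I^j(\phi,\beta)=0$ for $j\ge j_0$, where $j_0$ depends only on $\beta$ and on the level of $\phi$.
\item If $F$ is archimedean, then $I^j(\phi,\beta)=O(2^{-jk})$ for every $k$, uniformly for $\beta$ in a bounded subset of $C_c^\infty(U\setminus\{1\})$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\phi_j=\phi\circ\delta^j$ and $l(u)=\langle f,\log u\rangle$. After a change of variables, $I^j(\phi,\beta)$ is a fixed power of $|z|^j$ times
\begin{equation}\label{eq:rescaled}
\int_U\phi_j(u)\,\beta(u)\,\psi(z^{2j}l(u))^{-1}\,du .
\end{equation}

(1) Choose a lattice $L\subset\g$ compatible with the grading and with $\g=\vv\oplus\uu$. By scaling $L$, we can arrange that $\phi$ is bi-invariant under $\exp L$, that $\psi(\langle f,L\rangle)=1$, that each $J=\exp(z^{-j}L)$ is a group, and that
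$$
\log(\exp X\exp Y)\in X+Y+z^{-2j}L\qquad(X,Y\in z^{-j}L).
$$
Then $\chi(\exp X)=\psi(z^{2j}\langle f,X\rangle)$ is a character of $J$. Let $B$ be the closed subgroup generated by $\exp(z^{-j}L\cap\vv)$. It lies in $\ker\chi$, and $J=B(J\cap U)$ by successive approximation. Since the weights of $h$ on $\vv$ are at most $1$, we have $\delta^j(B)\subset\exp L$. So $\phi_j$ is bi-invariant under $B$.

For large $j$, the function $\beta$ is bi-invariant under $J\cap U$. If an element $u$ of its support intertwines $\chi$, then $\Ad(u)^{-1}f-f=O(|z|^{-j})$, uniformly in $u$. This is impossible for large $j$, as the support is compact and does not contain $1$. Lemma \ref{lem:average} now shows that \eqref{eq:rescaled} vanishes.

(2) For $X\in\vv$, write $\Ad(u)X=Y(u)+Z(u)$ with $Y(u)\in\vv$ and $Z(u)\in\uu$. Let $D_X$ be the vector field on $U$ whose value at $u$ is tangent to the curve $\exp(\epsilon Z(u))u$. On functions restricted from $G$, it acts as the right derivative along $X$ minus the left derivative along $Y(u)$. Therefore $D_X^k\phi_j$ is a sum, with polynomial coefficients, of derivatives of $\phi_j$ of order at most $k$ along $\vv$. Each such derivative costs at most a factor $2^j$. Hence
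$$
D_X^k\phi_j=O(2^{j(c'+k)})
$$
on compact sets, with $c'$ independent of $k$. On the other hand, $l$ is a homomorphism, so
$$
D_Xl(u)=\langle f,Z(u)\rangle=\langle f,\Ad(u)X\rangle .
$$
Write $\psi=e^{i\tau}$ with $\tau:F\to\mathbb R$ real linear. By \eqref{eq:free} and a partition of unity, we may assume that $\tau(D_Xl)$ has no zero on the support of $\beta$, for a single $X$. Each integration by parts along $D_X$ gains a factor $2^{-2j}$. After $k$ steps, \eqref{eq:rescaled} is $O(2^{j(c'-k)})$.
\end{proof}

\begin{thm}\label{thm:local}
Let $\phi$ be uniformly smooth. For $\beta\in C_c^\infty(U)$ with $\beta(1)=1$, the limit
$$
I_f(\phi)=\lim_{j\to\infty}I^j(\phi,\beta)
$$
exists and is independent of $\beta$. If $F$ is nonarchimedean, the sequence is constant from an index depending only on $\beta$ and the level of $\phi$. For $u_1,u_2\in U$, we have
$$
I_f\big(\phi(u_1\,\cdot\,u_2)\big)=\psi_f(u_1u_2)\,I_f(\phi).
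$$
\end{thm}
\begin{proof}
Choose $\beta_0\in C_c^\infty(U)$ equal to $1$ near the identity, and put $\eta=\beta_0-\beta_0\circ\delta$. Then $1=\beta_0+\sum_{i\ge1}\eta\circ\delta^{-i}$. By Lemma \ref{lem:shell}, we can define
$$
I_f(\phi)=I^0(\phi,\beta_0)+\sum_{i\ge1}I^i(\phi,\eta)=\lim_jI^j(\phi,\beta_0).
$$
We claim that $I^j(\phi,\beta_j)\to I_f(\phi)$ for every sequence $\beta_1,\beta_2,\dots$ converging to $\beta$ in $C_c^\infty(U)$. In the nonarchimedean case, $\beta_j=\beta$ for large $j$, and we apply Lemma \ref{lem:shell} to $\beta-\beta_0$. In the archimedean case, we have
$$
I^j(\phi,\beta_j)=I^0\big(\phi,\beta_0\cdot(\beta_j\circ\delta^{-j})\big)+\sum_{i\ge1}I^i\big(\phi,\eta\cdot(\beta_j\circ\delta^{i-j})\big).
$$
The functions $\eta\cdot(\beta_j\circ\delta^n)$ vanish for large $n$, uniformly in $j$. As $j\ge1$ and $n\in\Z$ vary, they form a bounded subset of $C_c^\infty(U\setminus\{1\})$. The claim follows from Lemma \ref{lem:shell} and dominated convergence. For the last assertion, change variables and take $\beta_j(u)=\beta(\delta^{-j}(u_1)^{-1}\,u\,\delta^{-j}(u_2)^{-1})$.
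\end{proof}

\begin{definition}
The \emph{local degenerate Whittaker period} of a unitary representation $\pi$ is the form
$$
I_{f,\pi}(\xi,\xi')=I_f\big(\langle\pi(\cdot)\xi,\xi'\rangle\big)
$$
on smooth vectors. If $\pi$ is irreducible, its \emph{local relative character} is
$$
J_{f,\pi}(\varphi)=I_f\big(g\mapsto\tr\pi(g)\pi(\varphi^\vee)\big),
$$
where $\varphi\in C_c^\infty(G)$ and $\varphi^\vee(g)=\varphi(g^{-1})$.
\end{definition}

\begin{thm}\label{thm:positive}
The form $I_{f,\pi}$ is $(U,\psi_f)$-equivariant and positive semidefinite. If $F$ is nonarchimedean, it induces a positive definite form on the twisted Jacquet module $\pi_{U,\psi_f}$, and
$$
\int_U\varphi(u)\psi_f(u)^{-1}\,du=\int J_{f,\pi}(\varphi)\,d\mu_G(\pi),
$$
where $\mu_G$ is the Plancherel measure of $G$.
\end{thm}
\begin{proof}
Take $\beta=\alpha^**\alpha$ with $\alpha\in C_c^\infty(U)$ of norm $1$. Then $\beta\circ\delta^{-j}=\alpha_j^**\alpha_j$ for some $\alpha_j$, and $I_{f,\pi}(\xi,\xi)=\lim\|\pi(\alpha_j\psi_f^{-1})\xi\|^2\ge0$.

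In the nonarchimedean case, take for $\beta$ the characteristic function of a compact open subgroup $U_0\subset U$. The sequence is eventually constant. So $I_{f,\pi}(\xi,\xi)=0$ if and only if $\int_{\delta^jU_0}\psi_f(u)^{-1}\pi(u)\xi\,du=0$ for large $j$. This is the condition that $\xi$ vanish in $\pi_{U,\psi_f}$. Finally, we integrate the inversion formula $\varphi(g)=\int\tr\pi(g)\pi(\varphi^\vee)\,d\mu_G(\pi)$ against $\psi_f^{-1}$ over $\delta^jU_0$. One value of $j$ works for all $\pi$, by Theorem \ref{thm:local}.
\end{proof}

\section{Reduction to a finite reductive group}\label{sec4}

From now on, $G$ is split and $f$ is unramified. The pullback of $\omega_s$ to the simply connected cover of the derived group is again a zonal spherical function, and $\Delta_G/L(1,s,\Ad)$ does not change. In Sections \ref{sec4} and \ref{sec5}, we may therefore assume that $G$ is simply connected.

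For a point $y$ of the apartment, we denote by $G_{y,c}$ and $\g_{y,c}$ the Moy--Prasad filtrations. Thus $\varpi^n\g_\alpha(\OF)\subset\g_{y,c}$ if and only if $\alpha(y)+n\ge c$. For $r\ge0$, we set $U_r=U\cap G_{rh,0}$ and $U_r^-=U\cap G_{rh,0+}$.

\begin{prop}\label{prop:depthzero}
We have $I_f(\omega_s)=\int_{U_{1/2}}\omega_s(u)\psi_f(u)^{-1}\,du$. In particular, $I_f(\omega_s)$ is a regular function of $s$.
\end{prop}
\begin{proof}
We have $U_j=\delta^j(U\cap K)$, and $U_r^-=U_{r'}$ for $r'$ slightly smaller than $r$. It suffices to show that the integral over $U_r\setminus U_r^-$ vanishes for $r>1/2$.

Put $y=rh$, $c=2r-1>0$ and $J=G_{y,c}$. We have $\g_{y,c}\cap\g_2=\varpi^{-1}\g_2(\OF)$ and $\g_{y,c+}\cap\g_2=\g_2(\OF)$. So $X\mapsto\psi(\langle f,X\rangle)$ defines a character $\chi$ of $J/G_{y,c+}\cong\g_{y,c}/\g_{y,c+}$. It agrees with $\psi_f$ on $J\cap U$ and is trivial on $B=J\cap K$. For $i\le1$, we have $c-ri>-1$, so the root subgroups of $J$ of weight $i$ lie in $K$. Hence $J=B(J\cap U)$. Also, $J\cap U\subset U_r^-$.

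Let $u=\exp(\sum X_i)\in U_r\setminus U_r^-$, with $X_i\in\g_i$, and let $i\ge1$ be minimal with $X_i\notin\g_{y,0+}$. The element $u$ normalizes $J$, and $\chi$ corresponds to the class of $\varpi f$ in $\g_{y,-c}/\g_{y,(-c)+}$. In this quotient, the component of weight $i-2$ of $\Ad(u)\varpi f-\varpi f$ is $\varpi[X_i,f]$. It is nonzero, as $\ad f$ is injective on $\g_i$ modulo $\varpi$. So $u$ does not intertwine $\chi$, and Lemma \ref{lem:average} applies.
\end{proof}

Set $\lambda=h/2$ and $\mathsf G=G_{\lambda,0}/G_{\lambda,0+}$. This is the group of $\Fq$-points of a split reductive group with roots $\Phi_\lambda=\{\alpha:\alpha(\lambda)\in\Z\}$. By rescaling the root subgroups, we identify it with the centralizer of $h(-1)$ in $G(\Fq)$. Let $\mathsf M\mathsf N$ be its parabolic subgroup defined by $\alpha(\lambda)\ge0$. Then $\mathsf N=U_{1/2}/U^-_{1/2}$, and $\psi_f$ descends to $\mathsf N$. The reduction of $f$ is even in the Lie algebra of $\mathsf G$, and $\Ind_{\mathsf N}^{\mathsf G}\psi_f$ is its generalized Gelfand--Graev representation.

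For $\mu\in\lambda+X_*(T)$, let $\mathsf Q_\mu\subset\mathsf G$ be the parabolic subgroup defined by $\alpha(\mu)\le0$. Note that $\mathsf Q_\lambda$ is the image of $K\cap G_{\lambda,0}$. We use the inner product $(\mu,\nu)=\sum_{\alpha\in\Phi}\alpha(\mu)\alpha(\nu)$. The next lemma is a form of the optimality of $h$ in the sense of Kempf.

\begin{lem}\label{lem:Kempf}
The space $\operatorname{Hom}_{\mathsf G}(\Ind_{\mathsf Q_\mu}^{\mathsf G}1,\Ind_{\mathsf N}^{\mathsf G}\psi_f)$ is zero if $|\mu|<|\lambda|$, and is one-dimensional if $\mu=\lambda$.
\end{lem}
\begin{proof}
The dimension is the number of double cosets $\mathsf Ng\mathsf Q_\mu$ such that $\psi_f$ is trivial on $\mathsf N\cap g\mathsf Q_\mu g^{-1}$. By the Bruhat decomposition, we may take $g=mw$, with $m\in\mathsf M$ and $w$ in the Weyl group of $\mathsf G$. Put $\nu=w\mu$ and $f'=\Ad(m)^{-1}f$ over $\Fq$. The condition says that $f'$ is a sum of root vectors for roots $-\alpha$ with $\alpha(\nu)>0$. These numbers are integers, so $\alpha(\nu)\ge1$.

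The map $(\ad f')^i:\g_i\to\g_{-i}$ is bijective and lowers $\nu$-weights by at least $i$. Taking its determinant gives
$$
2\sum_{\alpha(h)=i}\alpha(\nu)\ge i\dim\g_i,\qquad\text{that is,}\qquad\sum_{\alpha(h)=i}\alpha(\nu-\lambda)\ge0 .
$$
Multiplying by $i$ and summing over $i\ge1$, we get $(\nu-\lambda,\lambda)\ge0$. Hence $|\mu|^2\ge|\lambda|^2+|\nu-\lambda|^2$. This proves the first assertion. If $\mu=\lambda$, it forces $\nu=\lambda$, so the only possible double coset is $\mathsf N\mathsf Q_\lambda$. This one does contribute, since $\mathsf N\cap\mathsf Q_\lambda=1$.
\end{proof}

We now move $\lambda$ into the closure of the alcove $C$. Choose $d\in W_a$ with $x=d(\lambda)\in\bar C$, and let $W'$ be the stabilizer of $x$ in $W_a$. Conjugating our data by $K$ does not change $I_f(\omega_s)$. So we may assume that $d$ is minimal in $W'dW$. Then $W''=W'\cap dWd^{-1}$ is a standard parabolic subgroup, and $d(0)$ lies in the closed $W'$-chamber containing $C$. Let $\He'\subset\He$ be the Hecke algebra of $W'$, and let $\e''$ be the idempotent of $W''$. We have
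\begin{equation}\label{eq:absorb}
\e''T_d\e=T_d\e .
\end{equation}
Conjugation by $d$ identifies $\mathsf G$ with the reductive quotient at $x$, its Weyl group with $W'$, and $\mathsf Q_\lambda$ with the standard parabolic subgroup of type $W''$. Explicitly, $u\in W'$ corresponds to the linear part $\bar u$ of $d^{-1}ud$, and
\begin{equation}\label{eq:translation}
d^{-1}ud(0)=\lambda-\bar u\lambda .
\end{equation}
We write $\rho_E$ for the constituent of the unipotent principal series of $\mathsf G$ attached to an irreducible representation $E$ of $W'$.

Let $w'$ and $w''$ be the longest elements of $W'$ and $W''$. Let $\Sigma\subset\bc$ be the left cell and the two-sided cell of $W'$ containing $w'w''$, and put $D=\Sigma\cap\Sigma^{-1}$. Every $z\in W'$ which is minimal in $zW''$ satisfies $w'w''\le_Lz$. Consequently, among the $z\le_{LR}\bc$, we have $c_z\e''\ne0$ exactly when $z\in\Sigma$. Thus
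$$
\mathcal M=\operatorname{span}\{c_z\e'':z\in\Sigma\}
$$
is a left ideal of $\He'$, and
$$
\mathcal I=\e''\mathcal M=\operatorname{span}\{\e''c_z\e'':z\in D\}
$$
is a two-sided ideal of $\e''\He'\e''$. Let $\E$ be the set of irreducible representations $E$ in the family of $\bc$ with $E^{W''}\ne0$. For generic $v$ and for every $v>0$, the ideal $\mathcal M$ acts by zero on the simple $\He'$-modules outside $\E$, and $\mathcal I\cong\bigoplus_{E\in\E}\operatorname{End}(\e''E)$. Let $\epsilon_E$ be the identity of the summand indexed by $E$.

\begin{prop}\label{prop:finite}
The following hold.
\begin{enumerate}
\item Exactly one irreducible representation of $\mathsf G$ occurs in both $\Ind_{\mathsf Q_\lambda}^{\mathsf G}1$ and $\Ind^{\mathsf G}_{\mathsf N}\psi_f$. It is $\rho_{E_f}$ for some $E_f\in\E$.
\item Every $E\in\E$ is of the form $E_{f'}$ for an unramified $f'\in\OO$ with the same $h$.
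\item For $E\in\E$, we have $\dim E^{W''}=1$. Moreover, $E$ has no nonzero vector fixed by the stabilizer of an element $\mu\in\lambda+X_*(T)$ with $|\mu|<|\lambda|$.
\item As a function of $s$, the integral $I_f(\omega_s)$ is a constant multiple of $\Lambda(T_{d^{-1}}\epsilon_{E_f}T_d)$ at $v=q^{1/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the following case of \cite[Theorem 11.2]{Lu92}. Consider the geometric orbits having a rational point whose generalized Gelfand--Graev representation contains $\rho_E$. Among them, there is a unique one of maximal dimension. It depends only on the family of $E$, and its dimension is $|\Phi_\lambda|-2\ba(E\otimes\mathrm{sgn})$.

By Lemma \ref{lem:Kempf}, there is a unique common constituent $\rho_{E_f}$. The orbit of $f$ in the Lie algebra of $\mathsf G$ has dimension $|\Phi_\lambda|-2\ell(w'')$. Hence $\ba(E_f\otimes\mathrm{sgn})\le\ell(w'')=\ba(w'')$. On the other hand, $c_{w''}$ acts nontrivially on $E_f\otimes\mathrm{sgn}$, since $E_f^{W''}\ne0$. So $E_f\otimes\mathrm{sgn}$ belongs to the two-sided cell of $w''$, and $E_f$ belongs to $\bc$. This proves (1).

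It also shows that the maximal orbit for the family of $\bc$ is the orbit of $f$. Hence each $\rho_E$ with $E\in\E$ occurs in the generalized Gelfand--Graev representation of a rational point of this orbit. After conjugation by $\mathsf G$, that point has the cocharacter $h$, and lies in the open orbit of the centralizer of $h$ on $\g_{-2}$. Any lift $f'\in\g_{-2}(\OF)$ is unramified and lies in $\OO$. This proves (2), and (3) follows from Lemma \ref{lem:Kempf} applied to $f'$.

For (4), note that $G_{\lambda,0+}=(G_{\lambda,0+}\cap K)U^-_{1/2}$. In Proposition \ref{prop:depthzero}, we can therefore average $\omega_s$ on both sides over $G_{\lambda,0+}$. On $G_{\lambda,0}$, the result is a function on $\mathsf Q_\lambda\backslash\mathsf G/\mathsf Q_\lambda$. Up to a constant, $I_f(\omega_s)$ is its pairing with the element $\e_{\mathsf Q_\lambda}\e_{\mathsf N,\psi_f}\e_{\mathsf Q_\lambda}$ of $\C[\mathsf G]$, where the factors are the idempotents of the indicated characters. This element acts by zero on every irreducible representation other than $\rho_{E_f}$, in which $\mathsf Q_\lambda$ fixes a line. Its conjugate by $d$ is thus a multiple of $\epsilon_{E_f}$. Finally, the Iwahori average of the translate by $d$ of a spherical vector $\xi$ is $q^{-\ell(d)/2}T_d\xi$. This gives (4).
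\end{proof}

\section{The spherical relative character}\label{sec5}

By Proposition \ref{prop:finite}, we have to compute $\ch(T_{d^{-1}}\epsilon_ET_d)$. We first do so at $v=1$, and then determine the dependence on $v$. Let $2a$ be the codimension of $\OO^\vee$, and let $R_\sigma$ and $y_\sigma$ be as in Theorem \ref{thm:Bez} for this orbit. For $\gamma\in\Gamma$, set
$$
Z_\gamma(s,v)=\sum_{n\ge0}v^{-n}\tr\big((s,\gamma)\mid\C[\hat X]_n\big).
$$
Decomposing the direct image of the structure sheaf of $\tilde\OO$ shows that $Z_\gamma$ is a linear combination of the $R_\sigma$ with constant coefficients.

\subsection{The specialization $v=1$}

The following is a version of the character formula of Barbasch and Vogan \cite{BV85}, with the labelling given by Theorem \ref{thm:LMM}.

\begin{prop}\label{prop:one}
We have $\ba(\bc)=a$. Moreover, there is a bijection $\gamma\mapsto E(\gamma)$ from the conjugacy classes of $\Gamma$ to $\E$ such that, at $v=1$, the character $\ch(d^{-1}\epsilon_{E(\gamma)}d)$ is a nonzero multiple of $Z_\gamma$.
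\end{prop}
\begin{proof}
We view $\lambda$ as a weight of $\hg$. Its integral Weyl group is identified with $W'$ by $u\mapsto\bar u$. Choose a Borel subalgebra for which $\lambda$ is dominant and which gives the same simple reflections in $W'$. Let $M(\mu)$ be the Verma module of highest weight $\mu-\hat\rho$. We identify the complexified Grothendieck group of the block of $M(\lambda)$ with $\C[W']\e''$, by $[M(\bar u\lambda)]\mapsto u\e''$.

By the Kazhdan--Lusztig theorem, the simple modules have classes $\pm w'c_z\e''$, with $z$ minimal in $zW''$. By the results of Joseph, Barbasch--Vogan and Lusztig, the Gelfand--Kirillov dimension of such a module is $|\Phi^+|-\ba(z)$. This is half the dimension of the associated variety of its annihilator (see \cite{Ja83,BV85}). The simple modules killed by $\mathfrak J$ are those of minimal dimension, namely those with $z\in\Sigma$. Hence $\ba(\bc)=a$, and the classes of these modules span $w'\mathcal M=\mathcal M$.

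Next, consider the $\hat G$-equivariant Harish-Chandra bimodules with infinitesimal character $\lambda$ on the right and generalized infinitesimal character $\lambda$ on the left. We recall some facts from \cite{BG80} and \cite[Kapitel 6]{Ja83}. Let $\mathcal L(N)$ be the locally finite part of $\operatorname{Hom}_\C(M(\lambda),N)$.
\begin{itemize}
\item The functor $\mathcal L$ is exact. It takes a simple module to zero or to a simple bimodule with the same left annihilator, and all simple bimodules arise in this way.
\item The Grothendieck group of bimodules is $\e''\C[W']\e''$, where $\e''u\e''$ is the class of $\mathcal L(M(\bar u\lambda))$.
\item The projective functors from $\lambda$ to itself act on this group by right multiplications, and they span all right multiplications.
\item The multiplicity of $\chi_\nu$ in $\mathcal L(M(\bar u\lambda))$ is the multiplicity of the weight $\bar u\lambda-\lambda$ in $\chi_\nu$.
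\end{itemize}
The two annihilators of a simple bimodule have associated varieties of the same dimension, so if one of them is $\mathfrak J$, then so is the other. It follows that the $[X_\tau]$, for irreducible $\tau$, form a basis of $\mathcal I$. By \eqref{eq:Mac} and \eqref{eq:translation}, the $\hat G$-character of a bimodule of class $b$ is $\ch(d^{-1}bd)$.

Let $\theta$ be a projective functor. We have $\theta(X_\tau)=\theta(\mathcal U/\mathfrak J)\otimes_{\mathcal U/\mathfrak J}X_\tau$. The composition factors of $\theta(\mathcal U/\mathfrak J)$ are killed by $\mathfrak J$ on the right, so they are of the form $X_{\tau'}$. The bimodule $X_\tau$ is dualizable by Theorem \ref{thm:LMM}, hence flat over $\mathcal U/\mathfrak J$. Therefore $\theta$ acts on $\mathcal I$ as multiplication by an element of the representation ring of $\Gamma$. The elements
$$
x_\gamma=\sum_\tau\overline{\tr\tau(\gamma)}\,[X_\tau]
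$$
form a basis of common eigenvectors for these multiplications. Each of them thus spans a right ideal in $\mathcal I\cong\C^{\E}$, and so is a multiple of one $\epsilon_E$. By Theorem \ref{thm:LMM}, the $\hat G$-character of $x_\gamma$ is $Z_\gamma$ at $v=1$.
\end{proof}

\subsection{Dependence on $v$}

\begin{lem}\label{lem:lines}
In the basis $(\e''c_z\e'')_{z\in D}$ of $\mathcal I$, the set of lines $\{\C\epsilon_E:E\in\E\}$ is independent of $v>0$.
\end{lem}
\begin{proof}
Let $J_D$ be the subalgebra of the asymptotic algebra of $W'$ with basis $(t_z)_{z\in D}$. It acts on the right of the cell module $\mathcal M$ by its own structure constants, and this action commutes with $\He'$ \cite[18.10]{Lu03}. On $\mathcal I=\e''\mathcal M$, it is the regular representation, with $\e''c_z\e''$ corresponding to $t_z$. This action is faithful, and it commutes with left multiplication by $\mathcal I\cong\C^\E$. Since $\dim J_D=|\E|$, the image of $J_D$ is the algebra of all operators which are diagonal in the basis $(\epsilon_E)$. So the lines $\C\epsilon_E$ are the common eigenlines of $J_D$, whose matrices do not involve $v$.
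\end{proof}

The next lemma is where the minimality of $|\lambda|$ is used.

\begin{lem}\label{lem:clean}
For $z\in\Sigma$, we have $c_zT_d\e=(-1)^{\ell(d)}c_{zd}\e$.
\end{lem}
\begin{proof}
We first show that $c_z\e''T_y\e=0$ for $y<d$. Let $y_0\le y$ be the minimal element of $W'yW$. Suppose that $w<rw$ for a reflection $r$. Then $C$ and $wC$ lie on the same side of the wall of $r$, so
$$
|x-w(0)|\le|x-rw(0)|.
$$
Equality holds only if $r$ fixes $x$ or $w(0)$, and then $rw\in W'wW$. We apply this along a chain from $y_0$ to $d$. As $y_0\notin W'dW$, we get $|x-y_0(0)|<|x-d(0)|=|\lambda|$.

The element $T_y\e$ lies in $\He'T_{y_0}\e$. This module is a quotient of the module induced from the trivial character of $W'\cap y_0Wy_0^{-1}$. That subgroup is the stabilizer of $\mu=\lambda-d^{-1}y_0(0)$, and $|\mu|<|\lambda|$. By Proposition \ref{prop:finite}(3), the module has no constituent in $\E$ for generic $v$. So it is killed by $c_z\e''$, as claimed.

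Now $\overline{T_d}-T_d$ is a combination of the $T_y$ with $y<d$. By \eqref{eq:absorb}, it follows that $c_zT_d\e=c_z\e''T_d\e$ is bar-invariant. Since $T_uT_d=T_{ud}$ for $u\in W'$, the difference $c_zT_d\e-(-1)^{\ell(d)}c_{zd}\e$ lies in $\sum_wv\Z[v]T_w\e$. A bar-invariant element of this lattice is zero.
\end{proof}

For $u\in D$, we set $b_u=\e T_{d^{-1}}c_uT_d\e$. By \eqref{eq:absorb}, it is the image of $\e''c_u\e''$ under $b\mapsto\e T_{d^{-1}}bT_d\e$.

\begin{prop}\label{prop:constant}
For $u\in D$, the character $v^{-a}\ch(b_u)$ is a linear combination of the $R_\sigma$ with constant coefficients.
\end{prop}
\begin{proof}
Write $b_u=\sum_yp_{u,y}\,\e c_y\e$, where $y$ runs over the elements which are minimal in $WyW$. The $p_{u,y}$ are Laurent polynomials in $v$. Let $z_0\in D$ be the Duflo involution of $\Sigma$. For $z\in D$, Lemma \ref{lem:clean} and its image under the anti-involution $T_w\mapsto T_{w^{-1}}$ give
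$$
\e\,c_{(z_0d)^{-1}}c_{zd}\,\e=\e T_{d^{-1}}c_{z_0}c_zT_d\e=\sum_{u\in D}h_{z_0,z,u}\,b_u .
$$
Here the terms with $u\notin D$ vanish, because $\e''c_u\e''=0$ for them. Therefore
\begin{equation}\label{eq:matrix}
\sum_{u\in D}h_{z_0,z,u}\,p_{u,y}=h_{(z_0d)^{-1},\,zd,\,y}.
\end{equation}
Since $t_{z_0}$ is the unit of $J_D$ and $\ba(\bc)=a$, the matrix $(v^{-a}h_{z_0,z,u})_{z,u\in D}$ tends to the identity as $v\to\infty$. In particular, it is invertible over $\C(v)$.

Suppose that $y$ is not one of the $y_\sigma$. At $v=1$, the character $\ch(b_u)$ is a combination of the $R_\sigma$, by Proposition \ref{prop:one}. Theorem \ref{thm:Bez} and the injectivity of $\ch$ give $p_{u,y}(1)=0$. So the right hand side of \eqref{eq:matrix} vanishes at $v=1$. Its coefficients are nonnegative, so it vanishes identically. Hence $p_{u,y}=0$ for all $u$.

Suppose that $y=y_\sigma$. Then the right hand side of \eqref{eq:matrix} has degree at most $\ba(y)=a$, so $p_{u,y}$ is bounded as $v\to\infty$. All the structure constants in \eqref{eq:matrix} are bar-invariant, so $p_{u,y}$ is bar-invariant as well. Being a Laurent polynomial, it is constant. We conclude by Theorem \ref{thm:Bez}.
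\end{proof}

\begin{definition}\label{def:gamma}
By Lemma \ref{lem:lines}, the line $\C\epsilon_{E_f}$ at $v=q^{1/2}$ has the same coordinates as the line $\C\epsilon_{E(\gamma)}$ at $v=1$, for a unique conjugacy class $\gamma$ of $\Gamma$. We denote this class, and any element of it, by $\gamma_f$.
\end{definition}

We can now state the main result of this section.

\begin{thm}\label{thm:density}
Let $G$ be a split reductive group, $\OO\subset\g$ any nilpotent orbit, and $f\in\OO$ unramified. For $s$ in a compact subgroup of $\hat G$, we have
$$
I_f(\omega_s)=\frac{\Delta_G}{L(1,s,\Ad)}\sum_{n\ge0}q^{-n/2}\tr\big((s,\gamma_f)\mid\C[\hat X]_n\big).
$$
Every conjugacy class of $\Gamma$ is of the form $\gamma_f$ for some unramified $f\in\OO$.
\end{thm}
\begin{proof}
Let $(n_u)_{u\in D}$ be the coordinates of $\epsilon_{E_f}$ at $v=q^{1/2}$, and put $b=\sum n_ub_u$. By Proposition \ref{prop:constant}, both $v^{-a}\ch(b)$ and $Z_{\gamma_f}$ are combinations of the $R_\sigma$ with constant coefficients. They are proportional at $v=1$, by Proposition \ref{prop:one}. The $R_\sigma$ are linearly independent at $v=1$, by Theorem \ref{thm:Bez}. Hence $v^{-a}\ch(b)$ is a constant multiple of $Z_{\gamma_f}$. By Proposition \ref{prop:finite}(4), there is a constant $c$ with
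$$
I_f(\omega_s)A_0(s)=c\cdot Z_{\gamma_f}(s,q^{1/2}).
$$
We integrate this over the compact form of $\hat G$, where the series converge uniformly. By \eqref{eq:Mac}, the integral of $\omega_s(g)A_0(s)$ is the characteristic function of $K$. So the left hand side gives $\Vol(U\cap K)=1$. The right hand side gives $c$, since $\C[\hat X]^{\hat G}=\C$. Thus $c=1$. The last assertion follows from Proposition \ref{prop:finite}(2).
\end{proof}

\section{Local $L$-factor}\label{sec6}

The series in Theorem \ref{thm:density} need not converge at a nontempered parameter. To continue it there, we restrict to a Slodowy slice.

Let $(\hat e,\hat h,\hat f)$ be an $\mathfrak{sl}_2$-triple in $\hg$, with orbit $\hat\OO$ and centralizer $\hat H$, and define the $\hat\rho_k$ by \eqref{eq:rhok}. Let $t$ lie in a compact subgroup of $\hat H$, and put $s=t\,\hat h(q^{-1/2})$. These are the Satake parameters of the unramified Arthur parameters. We set
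$$
S=\hat e+\hg^{\hat f},\qquad \tilde S=\hat X\times_{\hg}S,\qquad Y=\kappa^{-1}(\hat e),
$$
where $Y$ is regarded as a finite set. The element $g=(s,\gamma_f,q^{1/2})$ of $\hat G\times\Gamma\times\C^\times$ acts on $\hg$ by $q\Ad(s)$. It fixes $\hat e$, and preserves $S$ and $\tilde S$.

\begin{prop}\label{prop:slice}
For any two orbits $\OO$ and $\hat\OO$, and any unramified $f\in\OO$, we have
$$
I_f(\omega_s)=\Delta_G\cdot\frac{\tr(g\mid\C[\tilde S])}{\prod_kL(\frac k2+1,t,\hat\rho_k)},
$$
and the trace converges absolutely. In particular, $I_f(\omega_s)=0$ unless $\hat\OO$ lies in the closure of $\OO^\vee$.
\end{prop}
\begin{proof}
Choose a finite free resolution $N_\bullet\otimes\C[\hg]$ of the $\C[\hg]$-module $\C[\hat X]$, where the $N_i$ are finite-dimensional representations of $\hat G\times\Gamma\times\C^\times$. For $s'$ in a compact subgroup, the trace of $(s',\gamma_f,q^{1/2})$ on $\C[\hg]$ is $L(1,s',\Ad)$. So Theorem \ref{thm:density} says that
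$$
I_f(\omega_{s'})=\Delta_G\sum_i(-1)^i\tr\big((s',\gamma_f,q^{1/2})\mid N_i\big).
$$
Both sides are regular functions of $s'$, so this holds for $s'=s$.

The map $\hat G\times S\to\hg$ is smooth. Hence restriction to $S$ is exact on $\hat G$-equivariant modules, and $N_\bullet\otimes\C[S]$ is a resolution of $\C[\tilde S]$. The element $g$ acts on the linear functions on $\hg^{\hat f}$ by $\bigoplus_kq^{-1-k/2}\hat\rho_k^\vee(t)$, and the $\hat\rho_k$ are self-dual. Its trace on $\C[S]$ therefore converges absolutely to $\prod_kL(\frac k2+1,t,\hat\rho_k)$. Taking the trace of $g$ on the resolution gives the result.
\end{proof}

We now take $\OO=\hat\OO^\vee$. Then $\OO$ is special, and $\hat\OO$ lies in the special piece of $\OO^\vee$. By Lemma \ref{lem:Lusztigcover}, the group $\Gamma=\bar A(\OO^\vee)$ acts transitively on $Y$. By Theorem \ref{thm:pieces}, the variety $\hat X$ is smooth at each $y\in Y$. We set
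$$
V_y=T_y\hat X/T_y(\hat G\cdot y).
$$
The symplectic form on $\tilde\OO$ extends to a symplectic form on the smooth locus of $\hat X$, since the boundary has codimension at least $2$. The orbit of $y$ covers $\hat\OO$ under the moment map, so it is a symplectic subvariety. Hence $V_y$ is a symplectic representation of the stabilizer of $y$ in $\hat H\times\Gamma$.

\begin{thm}\label{thm:main}
Let $G$ be a split reductive group, $\hat\OO\subset\hg$ any nilpotent orbit, and $f\in\hat\OO^\vee$ unramified. For $s=t\,\hat h(q^{-1/2})$ as above, we have
$$
I_f(\omega_s)=\Delta_G\cdot\frac{\mathcal Z(t,f)}{\prod_kL(\frac k2+1,t,\hat\rho_k)},\qquad
\mathcal Z(t,f)=\sum_{y\in Y^{(t,\gamma_f)}}L\big(\tfrac12,(t,\gamma_f),V_y\big).
$$
In particular:
\begin{enumerate}
\item If $\hat\OO$ is special, then $\mathcal Z(t,f)$ is the order of the centralizer of $\gamma_f$ in $\bar A(\hat\OO)$ when the image of $t$ is conjugate to $\gamma_f$, and is $0$ otherwise.
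\item If $t\in\hat H^\circ$ and $\gamma_f=1$, then $\mathcal Z(t,f)=|Y|\cdot L(\frac12,t,V_y)$ for any $y\in Y$.
\item We have $I_f(\omega_s)\ne0$ if and only if $(t,\gamma_f)$ fixes a point of $Y$. For each $t$, this holds for some unramified $f\in\hat\OO^\vee$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{prop:slice}, we have to compute the trace of $g$ on $\C[\tilde S]$. Consider the action of $z\in\C^\times$ on $\tilde S$ through $(\hat h(z)^{-1},1,z)$. Then $g$ is the product of $(t,\gamma_f,1)$ and the element $z=q^{1/2}$. This action has positive weights on $\hg^{\hat f}$.

The map $\hat G\times\tilde S\to\hat X$ is smooth. So $\tilde S$ is reduced and is smooth at each $y\in Y$, with tangent space $V_y$. As $\tilde S$ is finite over $S$, it is a disjoint union of cones, whose vertices are the points of $Y$. In particular, the weights of $\C^\times$ on $V_y$ are positive integers. The symplectic form has weight $2$, so all these weights are equal to $1$.

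A cone which is smooth at its vertex is isomorphic to its tangent space there. Hence a component whose vertex $y$ is fixed by $g$ contributes
$$
\sum_{n\ge0}q^{-n/2}\tr\big((t,\gamma_f)\mid\Sym^nV_y^\vee\big)=L\big(\tfrac12,(t,\gamma_f),V_y\big).
$$
The other components are moved by $g$ and contribute nothing. This proves the formula.

If $\hat\OO$ is special, then $V_y=0$, and $Y$ is a $\Gamma$-torsor on which $\hat H$ acts through $\bar A(\hat\OO)$. Every element of this group is conjugate to its inverse, and (1) follows. For (2), note that $\hat H^\circ$ fixes $Y$ pointwise and commutes with the transitive action of $\Gamma$. For (3), each term of $\mathcal Z(t,f)$ is positive, since $V_y$ is self-dual and $(t,\gamma_f)$ has eigenvalues of absolute value $1$. By transitivity, $(t,\gamma)$ has a fixed point for some $\gamma\in\Gamma$, and every class occurs as $\gamma_f$.
\end{proof}

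\begin{rem}
By Theorem \ref{thm:local}, $I_f$ gives a $(U,\psi_f)$-equivariant functional on the unramified representation with parameter $s$. Part (3) therefore shows that the spherical vector of every unramified Arthur representation is a test vector for a degenerate Whittaker model of the dual orbit.
\end{rem}

\section{Examples}\label{sec7}

When $\hat H^\circ=\mathrm{SL}_2$ and $t\in\hat H^\circ$, we denote by $\sigma$ the representation of $\mathrm{PGL}_2(F)$ with Satake parameter $t$.

\subsection{The period attached to $\mathrm{Spin}_9\backslash F_4$}

Here $G=F_4$ and $\hat\OO=C_3$, which is special with trivial component group. The dual orbit is the Richardson orbit of the Levi subgroup of type $B_3$. (This is $\tilde A_2$, since duality exchanges long and short roots; the label used in \cite{LW25} is $A_2$.) We have
$$
\hg=\Ad\oplus\Sym^2\oplus\Sym^6\oplus\Sym^{10}\oplus\big(\std\otimes(\Sym^3\oplus\Sym^9)\big).
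$$
The degrees of $F_4$ are $2,6,8,12$, so Theorem \ref{thm:main} gives
$$
I_f(\omega_s)=\frac{\zeta_F(8)\,\zeta_F(12)}{\zeta_F(4)\,L(1,\sigma,\Ad)\,L(\frac52,\sigma,\std)\,L(\frac{11}2,\sigma,\std)} .
$$
The factors involving $\sigma$ are those of \cite[Theorem 7.1]{LW25}.

\subsection{The minimal orbit of $E_8$}

This orbit is special with trivial component group, and $\hat H=E_7$. Let $\rho_{56}$ be the minuscule representation of $E_7$. Then $\hg=\Ad\oplus(\rho_{56}\otimes\Sym^1)\oplus\Sym^2$, and
$$
I_f(\omega_s)=\frac{\Delta_G}{\zeta_F(2)\,L(1,t,\Ad)\,L(\frac32,t,\rho_{56})}.
$$
The recipe in \eqref{eq:MWZ} gives $\hat\rho_{\hat\iota}=\rho_{56}$, but the factor $L(\frac12,t,\rho_{56})$ does not occur in the local relative character.

\subsection{The minimal orbits in types $B_2$ and $G_2$}

Let $(G,n)$ be $(\mathrm{Sp}_4,2)$ or $(G_2,3)$, and let $\hat\OO$ be the minimal orbit of $\hg$. It is not special, and both $\OO$ and $\OO^\vee$ are subregular. The element $f$ is a binary form of degree $n$ with unit discriminant. It defines an unramified \'etale algebra $F'$ of degree $n$ over $F$.

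We have $\Gamma=S_n$. Let $\mathfrak r$ be its reflection representation, and let $N$ be the irreducible representation of $\hat G$ of dimension $2n+1$. By \cite{BK94}, $\hat X$ is the closure of the minimal orbit in
$$
\mathfrak{so}_{2n+2}=\hg\oplus(N\otimes\mathfrak r).
$$
The element $\hat e$ lies in this orbit and is fixed by $\Gamma$. Hence $Y$ is a point, and $V_y=\hat eN\otimes\mathfrak r=\std\otimes\mathfrak r$.

To find $\gamma_f$, we compare the coefficients of the character of $N$ in $I_f(\omega_s)A_0=Z_{\gamma_f}$. The degrees in which $N$ occurs in $\C[\hat X]$ are among the positive weights on $N$ of the Dynkin element of $\OO^\vee$. So it occurs only in degree $2$, and the coefficient on the right is $q^{-1}\tr(\gamma_f\mid\mathfrak r)$.

By \eqref{eq:Mac}, the coefficient on the left is $q^{-n}$ times the integral of $\psi_f^{-1}$ over $U\cap(K\cup K\theta^\vee(\varpi)K)$, where $\theta$ is the highest root. This set consists of the elements $\exp(\varpi^{-1}X)$ with $X\in\uu(\OF)$ whose weight $2$ component reduces to a multiple of the $n$-th power of a linear form. For $\mathrm{Sp}_4$, this is the condition that a symmetric matrix have rank at most $1$. For $G_2$, it is the condition $X^2\equiv0$ in the seven-dimensional representation, which says that $\exp(\pm\varpi^{-1}X)$ has at most a simple pole. Let $m$ be the number of zeros of $f$ in $\mathbb P^1(\Fq)$. Since $\dim\g_4=n-2$, the coefficient is
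$$
q^{-n}\cdot q^{n-2}\big(1+m(q-1)-(q+1-m)\big)=q^{-1}(m-1).
$$
Thus the permutation $\gamma_f$ has $m$ fixed points, and it is the Frobenius class of $F'$. Writing $\sigma_{F'}$ for the base change of $\sigma$, we obtain
$$
\mathcal Z(t,f)=\frac{L(\frac12,\sigma_{F'})}{L(\frac12,\sigma)} .
$$
For $n=2$, this is the twisted central factor familiar from the Fourier coefficients of Saito--Kurokawa lifts. For $n=3$, it is the factor in Gross's conjecture \cite{BHLS25}, and the full formula is
$$
I_f(\omega_s)=\frac{\zeta_F(6)\,L(\frac12,\sigma_{F'})}{L(\frac12,\sigma)\,L(1,\sigma,\Ad)\,L(\frac32,\sigma,\Sym^3)} .
$$

\end{document}
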